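\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\prt}{\partial}
\newcommand{\F}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\ff}{\mathbf f}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{\Large\bf Painlev\'e representation of the Tracy--Widom distribution for every $\beta>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Painlev\'e II formulas for the Tracy--Widom distribution $F_\beta$ were found by Tracy and Widom for $\beta=1,2,4$ and by Rumanov for $\beta=6$. We prove two such formulas for every real $\beta>0$, rational or not. The first writes $F_\beta$ as a limit of expectations of the solution of a linear system of $\lceil\beta/2\rceil$ ordinary differential equations (ODEs). The coefficients are built from the Hastings--McLeod function and are evaluated along a one-dimensional diffusion. This diffusion is deterministic exactly when $\beta$ is even, and for $\beta=2,4,6$ the known formulas result. The second formula involves no randomness. We show that $F_\beta(t)$ is holomorphic in the half-plane $\re\beta>0$ and is the sum of an explicit, absolutely convergent series in $F_2(t),F_4(t),F_6(t),\dots$, each of which is given by one of the ODE systems. Both formulas extend to the rank one spiked distributions.
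\end{abstract}

\section{Introduction and main results}

Dyson's beta ensembles \cite{Dy} are gases of points with logarithmic repulsion at an arbitrary inverse temperature $\beta>0$. The values $\beta=1,2,4$ describe eigenvalues of real, complex and quaternion random matrices, and tridiagonal matrix models exist for all $\beta$ \cite{DE}. We refer to \cite{For} for the general theory. After centering and scaling, the rightmost point converges in law to the Tracy--Widom distribution $F_\beta$, which we normalize as in \cite{RRV}. For the three classical values, $F_\beta$ is obtained by quadratures from the Hastings--McLeod solution of Painlev\'e II \cite{TW1,TW2,HM}. This paper is about the role of Painlev\'e II at all the other values.

Bloemendal and Vir\'ag \cite{BV} showed that the equation
\begin{equation}\label{BV}
\Big(\prt_t+\frac2\beta\prt_{xx}+(t-x^2)\prt_x\Big)F^{(\beta)}(t,x)=0
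\end{equation}
has a unique bounded solution with
\begin{equation}\label{bc}
\begin{aligned}
F^{(\beta)}&\to1&&\text{as }t,x\to+\infty\text{ together},\\
F^{(\beta)}&\to0&&\text{as }x\to-\infty\text{ with $t$ bounded above}.
\end{aligned}
\end{equation}
For fixed $x$ this solution is the edge distribution of the ensemble with one spike, and $F^{(\beta)}(t,+\infty)=F_\beta(t)$. Following Rumanov, put $\kappa=\beta/2$ and $\F(t,x)=F^{(\beta)}(\kappa^{-2/3}t,\kappa^{-1/3}x)$. Then
\begin{equation}\label{FP}
(\kappa\prt_t+\Lc_t)\F=0,\qquad \Lc_t=\prt_{xx}+(t-x^2)\prt_x .
\end{equation}

For integer $\kappa$, Rumanov \cite{R1} constructed Lax pairs for \eqref{FP}, governed by a Calogero--Painlev\'e system of $\kappa$ particles. In \cite{R2} he reduced the case $\kappa=3$ to three linear ODEs with Painlev\'e II coefficients. Grava, Its, Kapaev and Mezzadri \cite{GIKM} showed that this Lax pair is a gauge transform of the standard one for Painlev\'e II, and Li \cite{Li} identified the solution that gives $F_6$. Bertola, Cafasso and Rubtsov \cite{BCR} found an isomonodromic form of the Calogero--Painlev\'e systems, and Its and Prokhorov \cite{IP} began their asymptotic analysis. These approaches to $F_\beta$ need $\kappa$ to be an integer, since it counts the particles. We know of no earlier Painlev\'e formula for any irrational $\beta$.

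Let $q$ be the Hastings--McLeod solution of $q''=tq+2q^3$, fixed by $q\sim\operatorname{Ai}$ at $+\infty$. As in \cite{R2}, set
\begin{equation}
u=(q')^2-tq^2-q^4=\int_t^\infty q(s)^2\,ds,\qquad r=-\frac{q'}q ,
\end{equation}
so that $F_2'=uF_2$. Let $(f,g)(t,x)$ be the solution of the Baik--Rains Lax pair \cite{BR}
\begin{equation}\label{Lax}
\prt_t\binom fg=\begin{pmatrix}0&q\\ q&-x\end{pmatrix}\binom fg,\qquad
\prt_x\binom fg=\begin{pmatrix}q^2&-xq-q'\\ -xq+q'&x^2-t-q^2\end{pmatrix}\binom fg
\end{equation}
with $f(t,0)=g(t,0)=\exp(-\int_t^\infty q)$. We write $f_j$ for the $j$th derivative of $f$ in its first variable.

For an integer $n\ge1$, define an $n\times n$ matrix $M(y,p)$, with indices $0,\dots,n-1$, by
\begin{equation}\label{M}
\begin{aligned}
M_{ji}&=\binom ji\big(u+2ir\big)^{(j-i)}(y)-2p\binom j{i-1}r^{(j-i+1)}(y)\qquad(i\le j),\\
M_{j,j+1}&=j+1-n .
\end{aligned}
\end{equation}
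All other entries vanish. Here $i$ is an index, superscripts denote derivatives, and $\binom j{-1}=0$.

Our first result is the following.

\begin{theorem}\label{T1}
Let $\beta=2\kappa>0$ and let $n\ge\kappa$ be an integer. For $T\in\R$ consider the diffusion $P_\sigma\ge0$, $\sigma\ge0$, given by
\begin{equation}\label{SDE}
dP=\frac{n-\kappa-2P\,r(Y)}{\kappa}\,d\sigma+\sqrt{\frac{2P}\kappa}\,dB,\qquad P_0=0,\qquad Y_\sigma=T-\sigma-P_\sigma,
\end{equation}
where $B$ is a Brownian motion. Let the row vector $c=(c_0,\dots,c_{n-1})$ solve
\begin{equation}\label{ODE}
\kappa\,\frac{dc}{d\sigma}=-c\,M(Y_\sigma,P_\sigma),\qquad c(0)=(1,0,\dots,0).
\end{equation}
Then for all real $t$ and $x$,
\begin{equation}\label{main1}
\begin{aligned}
F_\beta(\kappa^{-2/3}t)&=\lim_{T\to\infty}\E\,c_0(T-t),\\
\F(t,x)&=\lim_{T\to\infty}\E\sum_{j=0}^{n-1}c_j(T-t)\,f_j(Y_{T-t},x).
\end{aligned}
\end{equation}
\end{theorem}

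For $0<\beta\le2$ we may take $n=1$. Then $M=u$, and the theorem reads
\begin{equation}\label{scalar}
F_\beta(\kappa^{-2/3}t)=\lim_{T\to\infty}\E\exp\Big(-\frac1\kappa\int_t^Tu(s-P_{T-s})\,ds\Big).
\end{equation}
At $\beta=2$ we have $P\equiv0$, and this is the formula $F_2=\exp(-\int_t^\infty u)$ of Tracy and Widom. For $\beta<2$ the same formula holds once the argument of $u$ is randomly displaced. Since $u$ decreases, one immediate consequence is $F_\beta(\kappa^{-2/3}t)\le F_2(t)^{1/\kappa}$ for $\beta\le2$.

In general, $P$ behaves near zero like a squared Bessel process of dimension $2(n-\kappa)$. It vanishes identically exactly when $\kappa=n$. In that case \eqref{ODE}, written in the variable $t=T-\sigma$, becomes
\begin{equation}\label{sys}
n\,c_i'+(n-i)\,c_{i-1}=\sum_{j=i}^{n-1}\binom ji\big(u+2ir\big)^{(j-i)}c_j,\qquad 0\le i\le n-1,
\end{equation}
with $c_{-1}=0$. For $n=3$ this is equivalent to Rumanov's system, as shown in the Appendix. Our second result says that these deterministic systems already determine $F_\beta$ for all $\beta$.

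\begin{theorem}\label{T2}
For each $n\ge1$, system \eqref{sys} has exactly one solution with $c_0\to1$ and $c_i=O(t^{-i/2})$ as $t\to+\infty$. Let $\varphi_n$ be its component $c_0$. Then $F_{2n}(t)=\varphi_n(n^{2/3}t)$.

For every real $t$, the function $\beta\mapsto F_\beta(t)$ extends holomorphically to $\re\beta>0$. In this half-plane, and in particular for every $\beta>0$,
\begin{equation}\label{main2}
F_\beta(t)=\sum_{m=0}^\infty\binom{\beta/2-1}{m}\sum_{n=1}^{m+1}(-1)^{m+1-n}\binom m{n-1}\varphi_n(n^{2/3}t).
\end{equation}
The $m$th term is $O(m^{-1-\re\beta/2+\epsilon})$ for every $\epsilon>0$, locally uniformly in $t$. The same statements hold for $F^{(\beta)}(t,x)$, with $\varphi_n(n^{2/3}t)$ replaced by $\sum_jc_j(n^{2/3}t)f_j(n^{2/3}t,n^{1/3}x)$.
\end{theorem}

Thus every Tracy--Widom distribution is an explicit linear combination of the even ones, and it depends analytically on the temperature. We do not claim a finite ODE when $\beta$ is not even: there our formulas contain either an expectation or an infinite sum.

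Theorem \ref{T1} comes from a duality of Markov processes in the sense of \cite{Lig}. The duality function is the $\beta=2$ solution $f$, and it works for every $\kappa$. Expressing $\F$ through $f$ and $g$ goes back to \cite{BV} for $\kappa=2$ and to \cite{GIKM} for $\kappa=3$. Passing from even $\beta$ to all $\beta$ by analyticity is Selberg's idea \cite{Sel}, and \eqref{main2} is a Newton series of the kind studied in \cite{Nor}. In Selberg's finite-dimensional setting the required bound in $\beta$ is elementary. Here it is the main analytic step, because \eqref{BV} has no maximum principle when $\beta$ is complex.

The paper is organized as follows. Section 2 derives the duality identity from the Lax pair \eqref{Lax}. Section 3 proves Theorem \ref{T1}, and Section 4 treats system \eqref{sys}. Section 5 bounds the solution of \eqref{BV} for complex $\beta$ and completes the proof of Theorem \ref{T2}. The Appendix compares the cases $\kappa=1,2,3$ with the known formulas.

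\section{The Lax pair for $\kappa=1$}

We rely on three known results.

\medskip\noindent
(A) (\cite{RRV}; \cite[Theorem 1.7]{BV}, after rescaling.) Let
\[
dX_s=\kappa^{-1}(s-X_s^2)\,ds+\sqrt{2/\kappa}\,d\tilde B_s,\qquad X_t=x\in(-\infty,+\infty],
\]
where $\tilde B$ is a Brownian motion. Let $\theta$ be the time at which $X$ explodes to $-\infty$. Almost surely, either $\theta<\infty$ or $X_s/\sqrt s\to1$. Moreover $\mathbb P_{t,x}(\theta=\infty)=\F(t,x)$, also for $x=+\infty$. Paths driven by the same noise are ordered like their starting points.

\medskip\noindent
(B) (\cite{Baik}; \cite[Theorem 1.9]{BV}.) $F^{(2)}(t,x)=F_2(t)f(t,x)$.

\medskip\noindent
(C) (\cite{HM,FIKN}.) We have $q>0$ and $q'<0$. The asymptotic expansions of $q$ at $\pm\infty$, which begin with $\operatorname{Ai}(t)$ and $\sqrt{-t/2}$, can be differentiated any number of times. Hence $r>0$, and for every $k\ge0$,
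\begin{align}
&r^{(k)}=O(1),\quad u^{(k+1)}=O(|t|),\quad u\sim t^2/4&&(t\to-\infty),\label{minus}\\
&r=\sqrt t+O(t^{-1}),\quad r^{(k)}=O(t^{1/2-k}),\quad u^{(k)}=O(e^{-t})&&(t\to+\infty).\label{plus}
\end{align}

From now on the first variable of $f$ is called $y$, since it will differ from the time in $\Lc_t$. By \eqref{Lax}, $f_1=qg$ and $f_2=q^2f+(q'-xq)g$. Comparing with the formula for $\prt_xf$ gives
\begin{equation}\label{heat}
\prt_xf=f_2+2r(y)f_1 .
\end{equation}
This is a heat equation in which $x$ plays the role of time. Also, by (B), the product $F_2f$ solves \eqref{FP} with $\kappa=1$, so
\begin{equation}\label{k1}
\Lc_yf=-f_1-u(y)f .
\end{equation}

\begin{lemma}\label{L1}
We have $0\le f\le1$, and $f$ is nondecreasing in $x$. For every $j\ge0$:
\begin{enumerate}
\item[(i)] $f_j$, $\prt_xf_j$ and $\prt_{xx}f_j$ are bounded on each half-plane $y\le T$;
\item[(ii)] $f_j\to\delta_{j0}$ as $x\to+\infty$ and $f_j\to0$ as $x\to-\infty$, locally uniformly in $y$;
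\item[(iii)] $y^{-j/2}f_j$ is bounded on $y\ge1$, and tends to $\delta_{j0}$ as $x,y\to+\infty$ together.
\end{enumerate}
\end{lemma}

\begin{proof}
By (A) and (B), $f$ increases from $0$ to $1$ as $x$ runs over $\R$. The limits are locally uniform in $y$ by Dini's theorem. By \eqref{bc}, $f\to1$ as $x,y\to+\infty$ together.

Take $\ell=1$ when considering $y_0\le T$, and $\ell=y_0^{-1/2}$ when considering $y_0\ge1$. Rescale \eqref{heat} near $(y_0,x_0)$, by $\ell$ in $y$ and by $\ell^2$ in $x$. By \eqref{minus} and \eqref{plus}, the rescaled coefficient $2\ell r$ is bounded with all its derivatives, uniformly in $y_0$. Interior parabolic estimates \cite{LSU} then give, for every solution $v$ of \eqref{heat},
\[
|\prt_y^jv(y_0,x_0)|\le C_j\ell^{-j}\sup\{|v(y,x)|:\ |y-y_0|\le\ell,\ x_0-\ell^2\le x\le x_0\}.
\]
Applying this to $v=f$ and to $v=1-f$ proves all the claims about $f_j$. The $x$-derivatives in (i) are bounded because \eqref{heat} expresses them through $y$-derivatives with bounded coefficients.
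\end{proof}

\begin{lemma}[Duality identity]\label{L2}
Let $\ff=(f_0,\dots,f_{n-1})^{\mathsf T}$. For all real $s,y,x$, with $p=s-y$,
\begin{equation}\label{dual}
\Lc_s\ff=p\,\prt_{yy}\ff+\big(2p\,r(y)-n\big)\prt_y\ff-M(y,p)\,\ff .
\end{equation}
\end{lemma}

\begin{proof}
Since $\Lc_s=\Lc_y+p\,\prt_x$, equations \eqref{heat} and \eqref{k1} give
\[
\Lc_sf=p\,(f_2+2rf_1)-f_1-uf .
\]
Differentiate $j$ times in $y$ at fixed $s$. The operator $\Lc_s$ does not depend on $y$, and $\prt_yp=-1$, so
\[
\Lc_sf_j=p\,f_{j+2}+2p\,\prt_y^j(rf_1)-(j+1)f_{j+1}-2j\,\prt_y^{j-1}(rf_1)-\prt_y^j(uf).
\]
By the Leibniz rule,
\[
\prt_y^j(rf_1)=rf_{j+1}+\sum_{i=1}^j\binom j{i-1}r^{(j-i+1)}f_i,\qquad
j\,\prt_y^{j-1}(rf_1)=\sum_{i=1}^ji\binom jir^{(j-i)}f_i .
\]
Finally write $-(j+1)f_{j+1}=-n\,\prt_yf_j+(n-1-j)f_{j+1}$. The last term vanishes for $j=n-1$, so the remaining terms involve only the components of $\ff$. They add up to $-(M\ff)_j$.
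\end{proof}

The left side of \eqref{dual} acts only on $x$ and the right side only on $y$. Neither side contains $\kappa$, which will enter only through the speed at which time runs.

\section{The dual diffusion for general $\kappa$}

We begin with a verification lemma.

\begin{lemma}\label{L3}
Let $\Phi$ be a bounded $C^{1,2}$ solution of \eqref{FP} on $[t,T]\times\R$ that tends to $0$ as $x\to-\infty$, uniformly in time. Then
\[
\Phi(t,x)=\E_{t,x}[\Phi(T,X_T);\,\theta>T].
\]
\end{lemma}

\begin{proof}
By It\^o's formula, $\Phi(s,X_s)$ is a bounded local martingale up to time $\theta\wedge T$. On the event $\theta\le T$ it tends to $0$ as $s\uparrow\theta$. Optional stopping gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $t<T$. The drift in \eqref{SDE} is locally Lipschitz, and it equals $(n-\kappa)/\kappa\ge0$ at $P=0$. By the Yamada--Watanabe theorem there is a unique nonnegative solution. Since $r>0$, the drift is at most $(n-\kappa)/\kappa$. Hence $P$ does not explode and $\E P_\sigma\le(n-\kappa)\sigma/\kappa$. Moreover
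\begin{equation}\label{Y}
dY=\kappa^{-1}\big(2Pr(Y)-n\big)\,d\sigma-\sqrt{2P/\kappa}\,dB .
\end{equation}

In the region $y\le T$, $0\le p\le T-y$, estimate \eqref{minus} shows that all entries of $M(y,p)-u(y)I$ are $O(1+|y|)$, while $u(y)\sim y^2/4$ as $y\to-\infty$. The symmetric part of $M$ is therefore bounded below in this region, which contains $(Y_\sigma,P_\sigma)$ for $\sigma\ge0$. By \eqref{ODE}, $|c(\sigma)|$ is bounded by a deterministic constant for $0\le\sigma\le T-t$.

Put
\[
\Phi^T(s,x)=\E\big[c(T-s)\,\ff(Y_{T-s},x)\big],\qquad t\le s\le T .
\]
Apply It\^o's formula to $c(\sigma)\ff(Y_\sigma,x)$, using \eqref{ODE} and \eqref{Y}. At $\sigma=T-s$ we have $P_\sigma=s-Y_\sigma$. By Lemma \ref{L2}, the drift is therefore
\[
\kappa^{-1}c\,\big[P\,\prt_{yy}\ff+(2Pr-n)\prt_y\ff-M\ff\big]=\kappa^{-1}c\,\Lc_s\ff .
\]
For fixed $x$ this is bounded, by Lemma \ref{L1}(i). The integrand of the stochastic integral is $O(\sqrt P)$, so that integral is a martingale. Lemma \ref{L1}(i) also lets us take $x$-derivatives under the expectation. Hence $\Phi^T$ is a bounded $C^{1,2}$ solution of
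\[
\kappa\prt_s\Phi^T+\Lc_s\Phi^T=0,\qquad \Phi^T(T,x)=f(T,x).
\]

Almost surely $Y$ stays in a compact set for $0\le\sigma\le T-t$. By Lemma \ref{L1}(ii) and dominated convergence, $\Phi^T\to0$ uniformly in $s$ as $x\to-\infty$. For the same reason,
\begin{equation}\label{inf}
\Phi^T(t,+\infty)=\E\,c_0(T-t).
\end{equation}
Lemma \ref{L3} now gives
\begin{equation}\label{rep}
\Phi^T(t,x)=\E_{t,x}[f(T,X_T);\,\theta>T].
\end{equation}
On the event $\theta=\infty$ we have $X_T\to+\infty$, and so $f(T,X_T)\to1$. Thus $\Phi^T(t,x)\to\F(t,x)$ as $T\to\infty$. This is the second formula in \eqref{main1}.

By \eqref{rep}, the ordering of paths and the monotonicity of $f$,
\[
\Phi^T(t,x)\le\Phi^T(t,+\infty)\le\mathbb P_{t,+\infty}(\theta>T).
\]
Let $T\to\infty$ and then $x\to+\infty$. Both outer terms tend to $F_\beta(\kappa^{-2/3}t)$. With \eqref{inf}, this proves the first formula.
\end{proof}

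\section{The system for integer $\kappa$}

Let $\kappa=n$. We prove the first paragraph of Theorem \ref{T2}.

For large $t$ put $d_i=(2\sqrt t)^ic_i$. By \eqref{plus}, system \eqref{sys} takes the form
\[
d_0'=e_0(t)\cdot d,\qquad
d_i'=\frac{2\sqrt t}n\big(i\,d_i-(n-i)d_{i-1}\big)+e_i(t)\cdot d\qquad(i\ge1),
\]
with coefficient vectors $e_0=O(e^{-t})$ and $e_i=O(t^{-1})$. A bounded function $d$ on $[t_*,\infty)$ solves this system with $d_0\to1$ if and only if
\begin{align*}
d_0(t)&=1-\int_t^\infty e_0\cdot d\;ds,\\
d_i(t)&=\int_t^\infty e^{-\frac{4i}{3n}(s^{3/2}-t^{3/2})}\Big(\frac{2(n-i)}n\sqrt s\;d_{i-1}-e_i\cdot d\Big)ds .
\end{align*}
In the supremum norm, the terms containing $d_{i-1}$ explicitly define a nilpotent operator that is bounded uniformly in $t_*$. The other terms define an operator whose norm tends to $0$ as $t_*\to\infty$. So for large $t_*$ there is exactly one bounded solution. It extends to all real $t$, because \eqref{sys} is linear with smooth coefficients.

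With this solution put $\Phi(t,x)=c(t)\ff(t,x)$. System \eqref{sys} says that $nc'=cM(t,0)$. Lemma \ref{L2} with $p=0$ then gives
\[
n\prt_t\Phi+\Lc_t\Phi=\big(nc'-cM(t,0)\big)\ff=0 .
\]
By Lemma \ref{L1} and $c_i=O(t^{-i/2})$, the function $\Phi$ is bounded on each half-plane $t\ge t_0$. It tends to $0$ as $x\to-\infty$, locally uniformly in $t$, and to $1$ as $t,x\to+\infty$ together. Letting $T\to\infty$ in Lemma \ref{L3} and using (A), we get $\Phi=\F$. Letting $x\to+\infty$, we conclude that
\begin{equation}\label{even}
F^{(2n)}(n^{-2/3}t,n^{-1/3}x)=\sum_{j=0}^{n-1}c_j(t)f_j(t,x),\qquad F_{2n}(n^{-2/3}t)=\varphi_n(t).
\end{equation}

\section{Tracy--Widom distribution for complex $\kappa$}

In this section we work in the variables of \eqref{BV}, and $X$ denotes the diffusion of (A) written in these variables. It still satisfies $X_s/\sqrt s\to1$ when it does not explode.

\begin{proposition}\label{P}
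For $t\in\R$ and $x\in(-\infty,+\infty]$, the function $\kappa\mapsto F^{(2\kappa)}(t,x)$ extends holomorphically to $\re\kappa>0$. For every $\epsilon>0$ and every compact interval $I$ there is a constant $C$ such that
\begin{equation}\label{bound}
|F^{(2\kappa)}(t,x)|\le\exp\big(C\log^3(2+|\kappa|)\big)
\end{equation}
for $\re\kappa\ge\epsilon$, $t\in I$ and all $x$.
\end{proposition}

Below, constants depend only on $\epsilon$ and $I$, and we assume $\re\kappa\ge\epsilon$ and $t\ge\min I$.

\subsection{A truncated problem}

Choose a smooth function $a(t)>0$ with $a(t)=\sqrt t$ for $t\ge1$. Put $x=a(t)z$, and introduce the reversed time $\tau$ by $d\tau=-a\,dt$. Equation \eqref{BV} becomes
\begin{equation}\label{H}
H_\tau=\frac h\kappa H_{zz}+bH_z,\qquad h=a^{-3},\qquad b=\frac t{a^2}-z^2-\frac{a'}{a^2}z .
\end{equation}
The functions $h$, $t/a^2$ and $a'/a^2$ are bounded. For $t\ge1$,
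\begin{equation}\label{large}
h=t^{-3/2},\qquad h_\tau=\tfrac32h^2,\qquad b=1-z^2-\tfrac12hz .
\end{equation}

Fix a smooth function $\phi$ that vanishes for $z\le-2$ and equals $1$ for $z\ge-1$. Take $L>3$ so large that $b<0$ at $z=-L$. Let $H=H^{T,L}$ solve \eqref{H} for $t\le T$ and $|z|\le L$, with
\[
H|_{t=T}=\phi,\qquad H|_{z=-L}=0,\qquad H_z|_{z=L}=0 .
\]
For $\re\kappa>0$ this is a regular parabolic problem on a bounded interval, with data compatible to all orders. It has a unique smooth solution \cite{LM}. The solution is holomorphic in $\kappa$, since it is obtained by inverting an operator that depends holomorphically on $\kappa$.

For real $\kappa$, the value $H^{T,L}(t,x/a(t))$ is the expectation of $\phi$ at time $T$ for the process $X_s/a(s)$, killed at $-L$ and reflected at $L$. As $L\to\infty$ it tends to $\E_{t,x}[\phi(X_T/\sqrt T);\theta>T]$. By (A), this tends to $F^{(2\kappa)}(t,x)$ as $T\to\infty$, and the result tends to $F_{2\kappa}(t)$ as $x\to+\infty$.

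We will prove the bound \eqref{bound} for $H^{T,L}$ whenever $T\ge t_\kappa$, where
\[
t_\kappa=K\log^2(2+|\kappa|)
\]
and $K$ is a large constant. Proposition \ref{P} then follows by applying Vitali's theorem to each of the three limits.

\subsection{Two energy inequalities}

Put $W=H_z$ and $\delta=h\re(1/\kappa)$. Note that
\begin{equation}\label{delta}
\frac{h\epsilon}{|\kappa|^2}\le\delta\le\frac h\epsilon,\qquad
\frac{h^2}{|\kappa|^2\delta}=\frac h{\re\kappa}\le\frac h\epsilon .
\end{equation}
The second relation is what makes our estimates uniform in $\operatorname{Im}\kappa$. Integrals without limits are over $[-L,L]$.

The function $W$ satisfies $W_\tau=(\frac h\kappa W_z+bW)_z$. The expression in parentheses equals $H_\tau$, so it vanishes at $z=-L$. Also $W=0$ at $z=L$. For a smooth weight $w>0$, integration by parts gives
\begin{align*}
\frac d{d\tau}\int w|W|^2={}&-2\delta\int w|W_z|^2-2\re\Big(\frac h\kappa\int w_z\overline WW_z\Big)\\
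&+\int(w_\tau+b_zw-bw_z)|W|^2+\big(bw|W|^2\big)\big|_{z=-L}.
\end{align*}
The boundary term is nonpositive. Absorbing the second term into the first with the help of \eqref{delta}, we obtain
\begin{equation}\label{E1}
\frac d{d\tau}\int w|W|^2\le\int\Gamma_w\,w|W|^2,\qquad
\Gamma_w=\frac{w_\tau}w+b_z-b\frac{w_z}w+\frac h\epsilon\Big(\frac{w_z}w\Big)^2 .
\end{equation}

Next let $\zeta(z)$ be smooth, with $0\le\zeta\le1$, equal to $1$ for $z\le-\frac14$ and to $0$ for $z\ge0$. The same steps applied to \eqref{H} give
\begin{equation}\label{E0}
\frac d{d\tau}\int\zeta^2|H|^2\le-\delta\int\zeta^2|W|^2+\int\Big(\frac{4h}\epsilon\zeta_z^2-(b\zeta^2)_z\Big)|H|^2 .
\end{equation}

Fix a smooth function $w_0(z)>0$ with $w_0=|z|^3$ for $z\le-3$ and $w_0=z^{3/2}$ for $z\ge\frac12$. On these two half-lines $\Gamma_{w_0}$ equals $z+O(1)$ and $-z/2+O(1)$, respectively. Hence $\Gamma_{w_0}\le C$ everywhere. Since $1/w_0$ is integrable and $H$ vanishes at $-L$, we also have $\sup|H|^2\le C\int w_0|W|^2$. For $t\le t_\kappa$, inequality \eqref{E1} therefore yields
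\begin{equation}\label{crude}
\sup_z|H(t,z)|^2\le C\exp\big(C(1+t_\kappa^{3/2})\big)\int w_0|W(t_\kappa,z)|^2dz .
\end{equation}
It remains to control the solution on the arbitrarily long interval $[t_\kappa,T]$.

\subsection{The range of large $t$}

For large $t$ the transport in \eqref{H} has a sink near $z=-1$ and a source near $z=1$. It contracts the $L^2$ norm of $H$ near the sink and that of $W$ near the source. We combine the two norms, in the spirit of the anisotropic spaces used for hyperbolic flows \cite{FS}.

Let $\gamma(z)$ be smooth and nondecreasing, constant on each side of $[-\frac34,\frac34]$, with $\gamma(-\frac12)=0$ and $\gamma'\ge1$ on $[-\frac12,\frac12]$. Take
\[
w=w_0(z)\,e^{\sqrt t\,\gamma(z)} .
\]
By \eqref{large}, as $t\to\infty$ we have $w_\tau/w=O(t^{-1})$ and $h(w_z/w)^2=O(t^{-1/2})$, uniformly in $z$. For large $t$ we also have $b\ge\frac14$ on the support of $\gamma'$. Therefore
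\[
\Gamma_w\le
\begin{cases}
z-3/z+o(1)\le-1,& z\le-3,\\
C,&-3\le z\le-\frac12,\\
C-\frac14\sqrt t\le-1,&|z|\le\frac12,\\
-\frac z2-\frac3{2z}+o(1)\le-1,&z\ge\frac12 .
\end{cases}
\]
On $[-3,-\frac12]$ we have $\gamma\le0$, and so $w\le C$. Thus \eqref{E1} gives, for a constant $C_1>0$ and all large $t$,
\[
\frac d{d\tau}\int w|W|^2\le-\int w|W|^2+C_1\int_{-3}^{-1/2}|W|^2 .
\]

Let $J=[-\frac14,0]$. For $z\le-\frac14$ and large $t$ we have $-b_z=2z+h/2\le-\frac14$. So \eqref{E0} gives
\[
\frac d{d\tau}\int\zeta^2|H|^2\le-\frac14\int\zeta^2|H|^2-\delta\int_{-3}^{-1/2}|W|^2+C\int_J|H|^2 .
\]
Define
\[
\mathcal N=\int\zeta^2|H|^2+\frac\delta{C_1}\int w|W|^2 .
\]
In $\mathcal N_\tau$ the two integrals over $[-3,-\frac12]$ cancel. Since $\delta_\tau=\frac32h\delta\le\delta/2$ for large $t$, we get
\begin{equation}\label{N}
\mathcal N_\tau\le-\frac14\mathcal N+C\int_J|H|^2 .
\end{equation}

On $J$ we have $\gamma\ge\frac14$, so the weight $w$ is exponentially large there. By \eqref{delta},
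\[
\int_J|W|^2\le\omega^2\mathcal N,\qquad \omega=C|\kappa|\,t^{3/4}e^{-\sqrt t/8}.
\]
Let $\chi\ge0$ be a smooth function supported in $J$ with integral $1$, and put $\mu=\int\chi H$. By \eqref{H}, $\mu_\tau=\int(b\chi-\frac h\kappa\chi')W$. Also $|H-\mu|\le\int_J|W|$ on $J$. Hence
\begin{equation}\label{mu}
|\mu_\tau|\le C\omega\sqrt{\mathcal N},\qquad \int_J|H|^2\le C|\mu|^2+C\omega^2\mathcal N .
\end{equation}

If $K\ge256$, then $|\kappa|e^{-\sqrt t/16}\le1$ for $t\ge t_\kappa$. By increasing $K$ we can therefore make both $\sup\omega$ and $\int\omega\,d\tau$ over the range $t\ge t_\kappa$ as small as we wish, uniformly in $\kappa$. We also take $K$ so large that $t_\kappa\ge\max I$ and that the estimates above hold for $t\ge t_\kappa$.

At $t=T$ we have $\mu=1$. We also have $\mathcal N\le C$ there, because $\phi'$ is supported in $[-2,-1]$, where $w\le C$. Let $\mu_*$ be the maximum of $|\mu|$ for $t\in[t_\kappa,T]$. By \eqref{N} and \eqref{mu},
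\[
\mathcal N_\tau\le-\tfrac18\mathcal N+C\mu_*^2,
\]
so $\mathcal N\le C(1+\mu_*^2)$ on this interval. The first inequality in \eqref{mu} then gives
\[
\mu_*\le1+C(1+\mu_*)\int\omega\,d\tau\le1+\tfrac12(1+\mu_*).
\]
Thus $\mu_*\le3$ and $\mathcal N\le C$, uniformly in $T$, $L$ and $\kappa$.

Since $\gamma$ is bounded, it follows from this and \eqref{delta} that
\[
\int w_0|W(t_\kappa,z)|^2dz\le C|\kappa|^2\,t_\kappa^{3/2}\,e^{C\sqrt{t_\kappa}} .
\]
Inserting this in \eqref{crude} gives \eqref{bound} for $H^{T,L}$. Proposition \ref{P} is proved. \qed

\subsection{The Newton series}

Fix $t$ and $x\in(-\infty,+\infty]$, and write $G(\kappa)=F^{(2\kappa)}(t,x)$. Let $\re\kappa>0$ and $0<\epsilon<\min(1,\re\kappa)$. Put
\[
\Delta_m=\sum_{n=1}^{m+1}(-1)^{m+1-n}\binom m{n-1}G(n).
\]
For large $N$, let $\mathcal C_N$ be the boundary of the half-disc $\{\re\xi\ge\epsilon,\ |\xi-\epsilon|\le3N\}$. Hermite's formulas for interpolation at the points $1,\dots,N$ read
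\begin{align}
G(\kappa)-\sum_{m=0}^{N-1}\binom{\kappa-1}m\Delta_m&=\frac1{2\pi\mathrm i}\oint_{\mathcal C_N}\frac{G(\xi)}{\xi-\kappa}\prod_{j=1}^N\frac{\kappa-j}{\xi-j}\,d\xi,\label{rem}\\
\Delta_{N-1}&=\frac{(N-1)!}{2\pi\mathrm i}\oint_{\mathcal C_N}\frac{G(\xi)\,d\xi}{\prod_{j=1}^N(\xi-j)} .\label{coef}
\end{align}

On the arc of $\mathcal C_N$ we have $|\xi-j|\ge2N$, so $\prod_j|\xi-j|\ge2^NN!$. On the diameter write $\xi=\epsilon+\mathrm i\eta$. There $|\xi-j|\ge j-\epsilon$ for all $j$, and $|\xi-j|\ge\sqrt2\,(j-\epsilon)$ for $j\le|\eta|$. The latter holds for at least $\lfloor|\eta|/3\rfloor$ indices $j\le N$. Therefore
\[
\prod_{j=1}^N|\xi-j|\ge C^{-1}N!\,N^{-\epsilon}\,2^{|\eta|/6}.
\]
By \eqref{bound}, $G$ grows more slowly than any exponential. It follows that
\[
\oint_{\mathcal C_N}\frac{|G(\xi)|\,|d\xi|}{\prod_j|\xi-j|}\le\frac{CN^\epsilon}{N!}.
\]
Also $\prod_{j\le N}|\kappa-j|=O(N!\,N^{-\re\kappa})$, and $|\xi-\kappa|$ is bounded below on $\mathcal C_N$. So the remainder \eqref{rem} is $O(N^{\epsilon-\re\kappa})$, which tends to $0$. By \eqref{coef}, $\Delta_m=O(m^{\epsilon-1})$, while $\binom{\kappa-1}m=O(m^{-\re\kappa})$. These bounds are uniform for $t\in I$ and all $x$.

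Thus $G(\kappa)=\sum_m\binom{\kappa-1}m\Delta_m$, with terms of the size stated in Theorem \ref{T2}. Substituting the values $G(n)$ from \eqref{even} gives \eqref{main2} and its spiked version. This completes the proof of Theorem \ref{T2}. \qed

\section*{Appendix: the systems for $\kappa=1,2,3$}

\subsection*{$\kappa=1$.}
System \eqref{sys} is $c_0'=uc_0$, so $\varphi_1=\exp(-\int_t^\infty u)$, as in \cite{TW1}.

\subsection*{$\kappa=2$.}
The system is
\[
2c_0'=uc_0-q^2c_1,\qquad 2c_1'+c_0=(u+2r)c_1 .
\]
The solution selected in Theorem \ref{T2} is
\[
c_0=F_2^{1/2}\cosh\Big(\frac12\int_t^\infty q\Big),\qquad
c_1=\frac{F_2^{1/2}}q\sinh\Big(\frac12\int_t^\infty q\Big).
\]
Hence $F_4(2^{-2/3}t)=c_0(t)$ is the formula of \cite{TW2}, and $\F=c_0f+qc_1g$ is the spiked formula of \cite{BV}.

\subsection*{$\kappa=3$.}
The system is
\begin{align*}
3c_0'&=uc_0+u'c_1+u''c_2,\\
3c_1'+2c_0&=(u+2r)c_1+2(u+2r)'c_2,\\
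3c_2'+c_1&=(u+4r)c_2 .
\end{align*}
Put $\Lambda=(F_2q^2)^{1/3}$, so that $3\Lambda'=(u-2r)\Lambda$, and substitute
\[
c_0=\Lambda\mu_-,\qquad c_2=-\Lambda\mu_+/q^2,\qquad c_1=2rc_2-\Lambda\nu/q^2 .
\]
Using $u'=-q^2$ and $r'+q^2=u/q^2$, we find
\[
3\mu_+'=-2r\mu_+-\nu,\qquad 3\mu_-'=2r\mu_-+\nu,\qquad 3\nu'=2q^2\mu_--\frac{2u}{q^2}\mu_+ ,
\]
and $3(\ln c_0)'=u+\nu/\mu_-$. These are equations (1.15)--(1.17) and (4.16) of \cite{R2}.

\end{document}
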